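\documentclass[11pt]{article}
\usepackage{palatino,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\cut}{\mathsf{cut}}
\newcommand{\len}{\mathsf{len}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{{\bf Embedding Small Cuts into Low Treewidth \\ with Applications to Minimum Bisection}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
{\em Minimum Bisection} asks for a partition of an $n$-vertex graph into two equal halves with as few crossing edges as possible. The best known approximation ratio has been $O(\log n)$ since the work of R\"acke~\cite{Racke08}. If the halves may be unequal, a ratio of $O(\log \OPT)$ has been known since the 1990s~\cite{ENRS99}. For exact halves, the known ratios in terms of $\OPT$ alone are, to our knowledge, polynomial in $\OPT$.

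We give a randomized polynomial time $O(\log \OPT)$-approximation algorithm for Minimum Bisection, and more generally for cutting off any prescribed number of vertices. Up to a constant this is never worse than R\"acke's bound, and it is asymptotically better whenever $\OPT = n^{o(1)}$.

The algorithm comes from an embedding theorem. Every graph has a random host of treewidth $O(\log n)$ in which no cut gets cheaper, while any fixed cut with at most $k$ edges grows by a factor of only $O(\log k + \log\log n)$ with probability at least $1/2$. The proof builds on an idea of Lee~\cite{Lee16}: random-order ball carving loses only the logarithm of the size of a ball, so a preliminary step that controls the balls removes the dependence on $n$.
\end{abstract}

\section{Introduction}
This paper is about the following problem.
\begin{itemize}
\item[] {\bf $b$-Size Cut}
\item[] {\bf Input}: A simple undirected graph $G = (V,E)$ on $n$ vertices, and an integer $0 \le b \le n/2$.
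\item[] {\bf Output}: A set $S \subseteq V$ of exactly $b$ vertices.
\item[] {\bf Goal}: Minimize the number of edges between $S$ and $V \setminus S$.
\end{itemize}
The case $b = \lfloor n/2 \rfloor$ is {\em Minimum Bisection}. We write $\OPT$ for the optimal value. Inside asymptotic bounds, $\log x$ means $\log_2 \max(x,2)$. Three lines of earlier work are relevant.

\paragraph{Ratios in Terms of $n$.}
Feige and Krauthgamer~\cite{FK02} gave an $O(\log^2 n)$-approximation for Minimum Bisection, which becomes $O(\log^{1.5} n)$ with the algorithm of Arora et al.~\cite{ARV09}. R\"acke~\cite{Racke08} reached $O(\log n)$ by approximating all cuts of a graph with a distribution over trees. This is still the best known ratio; see the recent account of Bonnet~\cite{Bonnet26}, who proves that every constant ratio is NP-hard.

\paragraph{Ratios in Terms of $\OPT$.}
A large graph may have a small cut, and then one hopes for a ratio that depends only on the size of the cut. Even et al.~\cite{ENRS99} obtained an $O(\log \OPT)$-bicriteria approximation for balanced edge cuts. Feige et al.~\cite{FHL08} obtained an $O(\sqrt{\log \OPT})$-bicriteria approximation for balanced vertex separators. Anand et al.~\cite{ALLS24} extended the sample sets of Feige and Mahdian~\cite{FM06} to approximate Sparsest Cut and Small Set Expansion within factors polylogarithmic in the size of the optimal cut. None of these algorithms returns a side of a prescribed size.

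\paragraph{Parameterized Algorithms.}
Cygan et al.~\cite{CLPPS19} solve Minimum Bisection exactly in time $2^{O(\OPT^3)} n^{O(1)}$, later improved to $2^{O(\OPT \log \OPT)} n^{O(1)}$~\cite{CKL21}. Running the latter when $\OPT \log \OPT \le \log n$, and R\"acke's algorithm otherwise, gives the ratio $O(\OPT \log \OPT)$ in polynomial time. We know of no better bound in terms of $\OPT$. Even a single-exponential exact algorithm would only give $O(\OPT)$ in this way.

\medskip
These results leave open whether exact balance is compatible with a ratio polylogarithmic in $\OPT$.

\subsection{Our Results and Applications}
We show that it is, with a single logarithm. All our algorithms run in expected polynomial time and always return a feasible solution. They meet the stated ratio with probability at least $1 - 2^{-n}$.

\begin{thm}\label{thm:main}
$b$-Size Cut, and in particular Minimum Bisection, admits a randomized $O(\log \OPT)$-approximation algorithm.
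\end{thm}

For example, if $\OPT = \log^{10} n$, the ratio drops from $O(\log n)$ to $O(\log\log n)$. If $\OPT = n^{\Omega(1)}$, we match R\"acke's bound and do not improve it.

The main tool is not specific to bisection. For a labeling $\phi$ of the vertices of a multigraph $G$, let $\cut_G(\phi)$ be the number of edges whose endpoints have different labels.

\begin{thm}\label{thm:embed}
Given $G = (V,E)$ and $1 \le k \le n^2$, one can sample in expected polynomial time a multigraph $H$ of polynomial size with $V \subseteq V(H)$, and a tree decomposition of $H$ of width $O(\log n)$, such that the following hold.
\begin{enumerate}
\item Every labeling $\phi'$ of $V(H)$ satisfies $\cut_G(\phi'|_V) \le \cut_H(\phi')$.
\item For each fixed labeling $\phi$ of $V$ with $\cut_G(\phi) \le k$, with probability at least $1/2$ there is an extension $\phi'$ of $\phi$ to $V(H)$ with
\[
\cut_H(\phi') \le O(\log k + \log\log n) \cdot \cut_G(\phi).
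\]
\end{enumerate}
\end{thm}

Logarithmic treewidth is small enough for dynamic programming in polynomial time. We record two further applications. Neither violates its size constraints.

\begin{cor}\label{cor:parts}
For fixed $l$, partitioning a graph into $l$ parts of prescribed sizes with the fewest crossing edges admits a randomized $O(\log \OPT + \log\log n)$-approximation algorithm.
\end{cor}

\begin{cor}\label{cor:sse}
Given $1 \le b \le n/2$, minimizing $|E(S, V \setminus S)|/|S|$ subject to $1 \le |S| \le b$ admits a randomized $O(\log k)$-approximation algorithm, where $k$ is the number of edges leaving an optimal set.
\end{cor}

\section{Techniques}
Our starting point is Lee's $O(\log k)$-approximation for $k$-Vertex Separator~\cite{Lee16}. He uses the partition of Calinescu et al.~\cite{CKR05}, which carves balls of a random radius in a random order. Its loss is logarithmic in the number of vertices in a ball, however many balls are carved. In his problem, a spreading metric and a threshold step bound this number by $O(k)$.

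The sides of a bisection are large, so we must partition at all distance scales, and the balls cannot stay small. We instead control their {\em density}, the number of vertices divided by the radius. There are four steps.

\paragraph{1. Free Edges.}
By the duality of R\"acke~\cite{Racke08} (see also~\cite{AF09}), preserving cuts reduces to preserving the average edge length in a metric, which we may take to be a subdivision of $G$. A random edge set with marginals much smaller than $1/k$ is likely to miss a fixed cut of size $k$, as in the method of randomized contractions~\cite{CCHPP16}. On the metric side, this lets us make about a $1/K$ fraction of the edges {\em free}, for $K$ somewhat larger than $k$. We spend them on connecting the regions whose density exceeds $K \cdot \mathrm{polylog}\, n$. These regions are removed before the carving, in analogy with Lee's threshold step.

\paragraph{2. Freezing.}
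We would like to charge each edge to the growth of the logarithm of the density around it, which has range $O(\log K + \log\log n)$. But the density can rise and fall many times as the radius grows. We therefore contract the edges at every vertex whose density is far below its earlier maximum. A Vitali covering argument shows that long distances shrink by only a constant factor. After this, only increases of the maximum are charged.

\paragraph{3. Ports.}
The telescoping analysis of Fakcharoenphol et al.~\cite{FRT04} also loses a constant at each scale where the density does not grow. This already adds up to $\log n$ on a path. At such a scale, however, the edges that are cut gather around a few points. We route them through these points, which we call {\em ports}, as in the portal methods of Arora~\cite{Arora98} and Talwar~\cite{Talwar04}. This is why our hosts have small treewidth and are not trees.

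\paragraph{4. Dynamic Programming.}
Solving the problem exactly on the host gives the ratio $O(\log \OPT + \log\log n)$. The second term matters only when $\OPT$ is so small that the algorithm of~\cite{CLPPS19} takes polynomial time.

\section{Embedding with Free Edges}\label{sec:metric}
In this section $\Gamma = (V,E)$ is a connected graph with $N \ge 2$ vertices. Let $d$ be its shortest path distance and $B(x,r) := \{v : d(x,v) \le r\}$. For $F \subseteq E$, let $d_F$ be the shortest path distance when the edges of $F$ have length $0$ and all others have length $1$.

A {\em host} of $\Gamma$ is a multigraph $H$ with $V \subseteq V(H)$, together with the following data.
\begin{itemize}
\item Every vertex of $H$ has a {\em location} in $V$, and each vertex of $V$ is located at itself.
\item $E(H)$ is partitioned into paths, one for each $e \in E$. The path for $e$ joins the endpoints of $e$ and is called its {\em route}.
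\end{itemize}
Let $\len_F(e)$ be the sum, over the edges of the route of $e$, of the $d_F$-distance between the locations of their endpoints.

\begin{thm}\label{thm:metric}
Given $\Gamma$ and an integer $K \ge 2$, one can sample in expected polynomial time a set $F \subseteq E$, a host $H$ of polynomial size, and a tree decomposition of $H$ of width $O(\log N)$, such that $\E|F| = O(N/K)$ and
\[
\E[\len_F(e)] = O(\log K + \log\log N) \qquad \mbox{for every } e \in E.
\]
\end{thm}

\subsection{Densities}
Let $h := \lceil \log_2 N \rceil$, and let $q$ be the least positive multiple of $4$ with $2^q \ge h^2$. Set
\[
Q := 2^q, \qquad C := Q^{1/4}, \qquad L := KQ^2 .
\]
Then $2 \le C \le 2\sqrt{h}$ and $q = O(\log\log N)$. For integers $j \ge 0$, define the density and its running maximum by
\[
\theta_j(x) := \frac{|B(x,2^j)|}{2^j}, \qquad M_j(x) := \max_{0 \le j' \le j} \theta_{j'}(x) \ge 1 .
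\]
We will partition at {\em levels} $1 \le i < h$, using radius about $2^i$ at level $i$. The levels are grouped into {\em epochs}. Epoch $0$ contains the levels $i < 2q$, and epoch $t \ge 1$ contains the levels $q(t+1) \le i < q(t+2)$. The {\em resolution} of epoch $t$ is $s_t := Q^t$. Thus $s_t \le 2^{i-1}$ for every level $i$ of epoch $t$, and
\begin{equation}\label{eq:epoch}
Q s_t \le 2^i < Q^2 s_t \qquad \mbox{if } t \ge 1 .
\end{equation}
In epoch $t \ge 1$, a vertex $x$ has the first of the following types that applies.
\begin{itemize}
\item {\em Frozen}: $M_{qt}(x) > 80\, \theta_{qt}(x)$.
\item {\em Saturated}: $M_{qt}(x) \ge L$.
\item {\em Steady}: $M_{q(t+3)}(x) \le C \cdot M_{qt}(x)$.
\item {\em Growing}: all other vertices.
\end{itemize}
Let $\delta_t$ be the shortest path distance when edges with an endpoint frozen in epoch $t$ have length $0$ and all others have length $1$. Put $\delta_0 := d$.

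\begin{lem}\label{lem:freeze}
For all $t \ge 0$ and $u,v \in V$, we have $\delta_t(u,v) \le d(u,v) \le 2\delta_t(u,v) + s_t/4$.
\end{lem}
\begin{proof}
Only the second inequality for $t \ge 1$ needs proof. Write $s = s_t$, a multiple of $16$, and fix $z \in V$. Every frozen $y \in B(z,s/4)$ has an integer radius $1 \le a_y \le s$ with
\[
|B(y,a_y)|/a_y > 80\,|B(y,s)|/s .
\]
This forces $a_y < s/80$. Hence $B(y,a_y) \subseteq B(z,s/2) \subseteq B(y,s)$, and
\[
|B(y,a_y)| \ge \frac{80 a_y}{s}\, |B(z,s/2)| .
\]
Scan these balls by decreasing radius, and keep each one that is disjoint from those already kept. By the last inequality, the kept radii sum to at most $s/80$. Every frozen vertex of $B(z,s/4)$ is within distance $2a_y$ of the center $y$ of some kept ball. So on these vertices $d(z,\cdot)$ takes at most $\sum_{y \text{ kept}} (4a_y+1) \le s/16$ values.

Consider a path that starts at $z$ and stops when it first reaches distance $s/4$ from $z$. For each integer $0 \le p < s/4$, pick one of its edges whose endpoints are at distances $p$ and $p+1$ from $z$. At most $2 \cdot s/16$ of these $s/4$ edges have a frozen endpoint. So the path has $\delta_t$-length at least $s/8$.

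Now cut a $\delta_t$-shortest path from $u$ to $v$ into consecutive paths of this kind, followed by a remainder whose ends are at distance less than $s/4$. There are at most $8\delta_t(u,v)/s$ complete paths, and the ends of each are at distance $s/4$. The lemma follows.
\end{proof}

We next choose the first free edges. For $j \ge 0$, let $Y_j$ be a maximal subset of $\{y : \theta_j(y) \ge L\}$ with pairwise distances greater than $2 \cdot 2^j$. Then:
\begin{itemize}
\item Every $x$ with $\theta_j(x) \ge L$ is within distance $2 \cdot 2^j$ of $Y_j$.
\item $|Y_j| \le N/(L2^j)$, because the balls $B(y,2^j)$ for $y \in Y_j$ are disjoint. In particular $Y_j = \emptyset$ for $j > h$.
\end{itemize}
Form an auxiliary graph on $Y_j$ by joining pairs at distance at most $6 \cdot 2^j$, and take a spanning tree of each of its components. Replace each tree edge by a shortest path of $\Gamma$. Let $F_0$ be the set of edges on all these paths, over all $j$. Then
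\begin{equation}\label{eq:F0}
|F_0| \le 6(h+1)N/L .
\end{equation}

\subsection{Partitioning at One Level}
Fix a level $i$ in epoch $t$, and let $r := 2^i$ and $W_i := \{w : \theta_{i+3}(w) \ge 2CL\}$. A {\em level-$i$ partition} of $V$ is sampled as follows.
\begin{itemize}
\item Draw a uniform $\rho \in [r,2r]$ and, independently, a uniform ordering of $V$.
\item Let $U := \{v : \delta_t(v,w) \le \rho \mbox{ for some } w \in W_i\}$. The components of $\Gamma[U]$ are the {\em heavy} parts.
\item Assign each $v \notin U$ to the first vertex $w$ in the ordering with $\delta_t(v,w) \le \rho$. The vertices assigned to the same $w$ form a {\em light} part.
\end{itemize}
By Lemma~\ref{lem:freeze},
\begin{equation}\label{eq:five}
\delta_t(v,w) \le \rho \quad \Longrightarrow \quad d(v,w) \le 5r .
\end{equation}
Diameters below are measured in the whole graph.

\begin{lem}\label{lem:diam}
Every light part has $d$-diameter at most $10r$. Every part has $d_{F_0}$-diameter at most $42r$.
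\end{lem}
\begin{proof}
For light parts both claims follow from~\eqref{eq:five}. Each $v \in U$ is within distance $5r$ of $W_i$, and so within distance $21r$ of some $y(v) \in Y_{i+3}$. If $v,v' \in U$ are adjacent, then $d(y(v),y(v')) \le 42r+1 \le 6 \cdot 2^{i+3}$, and hence $d_{F_0}(y(v),y(v')) = 0$. By connectivity this equality holds for all $v,v'$ in the same heavy part, which gives $d_{F_0}(v,v') \le 42r$.
\end{proof}

A set is {\em split} if it is not contained in one part. Define
\[
g_i(x) := \ln \frac{|B(x,8r)|}{|B(x,r/2)|} \quad \mbox{if } x \notin W_i, \qquad\qquad g_i(x) := 0 \quad \mbox{if } x \in W_i .
\]
Note that $0 \le g_i(x) \le h$. The next lemma is the argument of~\cite{CKR05,FRT04}, adapted to the heavy parts.

\begin{lem}\label{lem:split}
Let $A$ induce a connected subgraph of $\Gamma$, with $x \in A \subseteq B(x,a)$. Then $A$ is split with probability at most $\frac{4a}{r}(1+g_i(x))$.
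\end{lem}
\begin{proof}
We may assume $a \le r/4$, as otherwise the bound exceeds $1$. If $A \subseteq U$, then $A$ lies in one heavy part. This always happens if $x \in W_i$, so assume $x \notin W_i$. The $\delta_t$-distances from the vertices of $A$ to $W_i$ differ by at most $2a$. So $U$ contains some but not all of $A$ with probability at most $2a/r$.

It remains to bound the probability that $A$ is disjoint from $U$ and split. Let $\mathrm{lo}(w)$ and $\mathrm{hi}(w)$ be the minimum and maximum of $\delta_t(w,v)$ over $v \in A$. They differ by at most $2a$. Number the vertices $w_1, \dots, w_N$ by nondecreasing $\mathrm{lo}$. Let $w_p$ be the first vertex in the random ordering with $\mathrm{lo}(w_p) \le \rho$. Then $w_p$ precedes $w_1, \dots, w_{p-1}$ in that ordering, and $A$ can be split only if $\mathrm{lo}(w_p) \le \rho < \mathrm{hi}(w_p)$. For fixed $p$, these two independent events both occur with probability at most $\frac{1}{p} \cdot \frac{2a}{r}$.

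The second event restricts $p$ in two ways. First, it requires $\mathrm{lo}(w_p) \le 2r$. Then $w_1, \dots, w_p$ are within $\delta_t$-distance $9r/4$ of $x$, so $p \le |B(x,8r)|$ by Lemma~\ref{lem:freeze}. Second, it requires $\mathrm{lo}(w_p) > r - 2a \ge r/2$. Every $w \in B(x,r/2)$ has $\mathrm{lo}(w) \le r/2$, so $p > |B(x,r/2)|$. The sum of $1/p$ over this range is at most $g_i(x)$.
\end{proof}

\subsection{The Hierarchy and Its Ports}
We build a rooted tree of {\em clusters} from the top down. The root is $V$, at level $h$. Equal sets at different levels count as different clusters. Let $P := c_0 Cq$ for a sufficiently large absolute constant $c_0$. For $i = h-1, \dots, 1$, let $t$ be the epoch of $i$, and treat each cluster $X$ of level $i+1$ as follows.
\begin{itemize}
\item If $t \ge 1$, let $R_X$ be a maximal set of vertices of $X$ that are steady in epoch $t$ and have pairwise distances greater than $2s_t$. If $t = 0$, let $R_X := \emptyset$.
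\item Sample fresh level-$i$ partitions of $V$ until one of them splits $B(y,3s_t)$ for at most $P$ vertices $y \in R_X$.
\item The children of $X$ are its nonempty intersections with the parts of that partition. The {\em ports} of $X$ are the pairs $(X,y)$ with $y \in R_X$ for which $B(y,3s_t)$ is split.
\end{itemize}
The children of a level-$1$ cluster are its singletons, at level $0$. Every cluster gets an arbitrary one of its vertices as its {\em center}. By Lemma~\ref{lem:diam}, and since $2^h \ge N$,
\begin{equation}\label{eq:diam}
\mbox{every cluster of level $i$ has $d_{F_0}$-diameter at most } 42 \cdot 2^i .
\end{equation}

\begin{lem}\label{lem:ports}
Each sampled partition is accepted with probability at least $1/2$.
\end{lem}
\begin{proof}
Assume $R_X \ne \emptyset$, and write $r = 2^i$ and $s = s_t$. Since $q \ge 4$, we have $i+5 \le q(t+3)$. A steady vertex $y$ is neither saturated nor frozen, so for all $j \le i+5$,
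\begin{equation}\label{eq:steady}
\theta_j(y) < CL \qquad \mbox{and} \qquad \theta_j(y) \le 80C\, \theta_{qt}(y) .
\end{equation}

We first claim that $X$ has $d$-diameter at most $20r$. This holds if $X$ is the root or comes from a light part. Suppose that it comes from a heavy part, and take $y \in R_X$. By~\eqref{eq:five} at level $i+1$, some $w \in W_{i+1}$ has $d(y,w) \le 10r$. Then $|B(y,32r)| \ge |B(w,16r)| \ge 32CLr$. So $\theta_{i+5}(y) \ge CL$, contradicting~\eqref{eq:steady}.

Choose $y_0 \in R_X$ minimizing $|B(y_0,s)|$. The balls $B(y,s)$ for $y \in R_X$ are disjoint, and by the claim they lie in $B(y_0,32r)$. Hence~\eqref{eq:steady} gives
\[
|R_X| \le \frac{|B(y_0,32r)|}{|B(y_0,s)|} \le 80C \cdot \frac{32r}{s} .
\]
For each $y \in R_X$, \eqref{eq:epoch} and~\eqref{eq:steady} also give
\[
g_i(y) \le \ln \frac{|B(y,8r)|}{|B(y,s)|} \le \ln(640\,CQ^2) = O(q) .
\]
By Lemma~\ref{lem:split}, the expected number of split balls is at most $|R_X| \cdot \frac{12s}{r} \cdot O(q) = O(Cq)$. Markov's inequality finishes the proof when $c_0$ is large enough.
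\end{proof}

Thus the construction takes expected polynomial time, and the rejection step at most doubles the probability of any event about the sampled partition. A set $A$ with $|A| \ge 2$ {\em breaks at level $i$} if the lowest cluster containing it has level $i+1$. Let $A$ be as in Lemma~\ref{lem:split}, with $a \ge 1$. Conditioning on the clusters of level $i+1$ gives
\begin{equation}\label{eq:break}
\Pr[A \mbox{ breaks at level } i] \le \frac{8a}{2^i}\,(1+g_i(x)) \qquad (0 \le i < h).
\end{equation}
Here we set $g_0 := 0$, and the case $i = 0$ is trivial.

We can now complete the set of free edges. For each $j$ and each $y \in Y_j$, let $X(y,j)$ be the lowest cluster containing $B(y,3 \cdot 2^j)$. Take a $d_{F_0}$-shortest path from $y$ to the center of $X(y,j)$. Let $F$ consist of $F_0$ and the edges of all these paths.

\begin{lem}\label{lem:F}
$\E|F| = O(N/K)$.
\end{lem}
\begin{proof}
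By~\eqref{eq:diam} and~\eqref{eq:break}, the expected number of edges outside $F_0$ on the path for $(y,j)$ is at most
\[
\sum_{i=0}^{h-1} \frac{24 \cdot 2^j}{2^i}\,(1+h) \cdot 42 \cdot 2^{i+1} = O(2^j h^2) .
\]
Summing over $j \le h$ and $y \in Y_j$, and adding~\eqref{eq:F0}, gives $\E|F| = O(h^3N/L)$. Finally, $L \ge Kh^4$.
\end{proof}

\subsection{The Host}
The vertices of $H$ are the clusters and the ports, where the level-$0$ cluster $\{x\}$ is identified with $x$. A cluster is located at its center, and a port $(X,y)$ is located at $y$.

Fix in advance one endpoint $x$ of each edge $e = xx'$ of $\Gamma$. Suppose that $\{x,x'\}$ breaks at level $i$, and let $X$ be the cluster of level $i+1$ containing it. We add a route for $e$, made of new edges, in one of three ways.
\begin{enumerate}
\item {\em Level $i$ is in an epoch $t \ge 1$ in which $x$ is saturated.} Choose $j \le qt$ with $\theta_j(x) \ge L$, and $y \in Y_j$ with $d(x,y) \le 2 \cdot 2^j$. Both $x$ and $x'$ belong to $X(y,j)$. The route is $x,\ X(y,j),\ x'$. The center of $X(y,j)$ is at $d_F$-distance $0$ from $y$, so $\len_F(e) \le 5s_t$.

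\item {\em Level $i$ is in an epoch $t \ge 1$ in which $x$ is steady.} Choose $y \in R_X$ with $d(x,y) \le 2s_t$. The ball $B(y,3s_t)$ contains $x$ and $x'$, so it was split, and $(X,y)$ is a port. Let $Z$ and $Z'$ be the clusters of level $qt$ containing $x$ and $x'$. The route is $x,\ Z,\ (X,y),\ Z',\ x'$. By~\eqref{eq:diam}, $\len_F(e) = O(s_t)$.

\item {\em Otherwise}, the route is $x,\ X,\ x'$. By~\eqref{eq:diam}, $\len_F(e) = O(2^i)$.
\end{enumerate}

\begin{lem}\label{lem:tw}
The cluster tree gives a tree decomposition of $H$ of width $O(\log N)$.
\end{lem}
\begin{proof}
Regard a cluster as its own ancestor. Let the bag of a cluster $Z$ contain all its ancestors, and the ports of those ancestors that are at most $2q$ levels above $Z$. A cluster $X$ then appears exactly in the bags of its subtree. A port of $X$ appears exactly in the top $2q+1$ levels of that subtree. Both sets of bags are connected.

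There are two kinds of edges in $H$. The first joins a vertex $v \in V$ to a cluster containing $v$, and it lies in the bag of $\{v\}$. The second joins a port of $X$ to a descendant $Z$ that is $i+1-qt \le 2q$ levels below $X$, and it lies in the bag of $Z$. Each bag has size at most $h+1+(2q+1)P = O(h + Cq^2) = O(h)$.
\end{proof}

\begin{lem}\label{lem:len}
Every edge $e$ satisfies $\E[\len_F(e)] = O(\log K + \log\log N)$.
\end{lem}
\begin{proof}
Let $e = xx'$, with $x$ its fixed endpoint. We divide the expectation according to the level at which $e$ breaks, and apply~\eqref{eq:break} with $a = 1$. Level $0$ contributes $O(1)$.

If $x$ is frozen in epoch $t$, then $\delta_t(x,x') = 0$. In every partition of that epoch, $x$ and $x'$ are either adjacent vertices of $U$ or assigned to the same vertex. So the epoch contributes nothing.

If $x$ is saturated or steady in epoch $t$, then by~\eqref{eq:epoch} each level $i$ of the epoch contributes $O(s_t) \cdot 8(1+h)/2^i = O(h/Q)$. All such levels together contribute $O(h^2/Q) = O(1)$.

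This leaves epoch $0$ and the epochs in which $x$ is growing. Such an epoch $t$ contributes $O(q + \Sigma_t)$, where $\Sigma_t$ is the sum of $g_i(x)$ over its levels. Define
\[
\mu_t := \ln \min(M_{qt}(x),\, 2CL) .
\]
This sequence is nondecreasing and lies in $[0, \ln(2CL)]$. Fix $t$, and let
\[
D := \exp(\mu_{t+3})\, Q^{t+3}, \qquad \psi(j) := \ln \min(|B(x,2^j)|,\, D) .
\]
The function $\psi$ is nonnegative and nondecreasing. Every level $i$ of epoch $t$ has $i+3 \le q(t+3)$. If $x \notin W_i$, then $\theta_{i+3}(x) \le \exp(\mu_{t+3})$. So $|B(x,2^{i+3})| \le D$, and $g_i(x) = \psi(i+3) - \psi(i-1)$. If $x \in W_i$, then $g_i(x) = 0 \le \psi(i+3) - \psi(i-1)$. Since $i-1 \ge qt$, telescoping gives
\begin{equation}\label{eq:tele}
\Sigma_t \le 4\,(\ln D - \psi(qt)) .
\end{equation}
For $t = 0$ this shows that $q + \Sigma_0 = O(q + \ln(2CL))$.

Now suppose that $x$ is growing in epoch $t \ge 1$. As $x$ is not saturated, $\exp(\mu_t) = M_{qt}(x) < L$. As $x$ is not frozen, $|B(x,s_t)| \ge \exp(\mu_t)\, Q^t/80$, and $D$ obeys the same lower bound. So~\eqref{eq:tele} gives
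\[
\Sigma_t \le 4\,(\mu_{t+3} - \mu_t + 3\ln Q + \ln 80) .
\]
As $x$ is not steady, both $M_{q(t+3)}(x)$ and $2CL$ exceed $C \cdot M_{qt}(x)$. Hence $\mu_{t+3} - \mu_t \ge \ln C = \frac{q}{4}\ln 2$, and therefore $q + \Sigma_t = O(\mu_{t+3} - \mu_t)$. Finally,
\[
\sum_{t} (\mu_{t+3} - \mu_t) \le 3\ln(2CL) = O(\log K + q). \qedhere
\]
\end{proof}

Lemmas~\ref{lem:F}, \ref{lem:tw} and~\ref{lem:len} prove Theorem~\ref{thm:metric}.

\section{Minimum Bisection}

\subsection{From Lengths to Cuts}
We follow R\"acke's reduction~\cite{Racke08}, except that loads are capped at $K$. The cap is what pays for the free edges.

Let $G = (V,E)$ have $n$ vertices and $m$ edges. A {\em $K$-model} of $G$ consists of a multigraph $H$ of polynomial size with $V \subseteq V(H)$, a tree decomposition of $H$ of width $O(\log n)$, and a function $\lambda : E \to \{0, \dots, K\}$, subject to two conditions.
\begin{itemize}
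\item[(a)] Every labeling $\phi'$ of $V(H)$ satisfies $\cut_G(\phi'|_V) \le \cut_H(\phi')$.
\item[(b)] For a labeling $\phi$ of $V$, let $\lambda(\phi)$ be the sum of $\lambda(e)$ over the edges cut by $\phi$. If $\lambda(\phi) < K$, then $\phi$ has an extension $\phi'$ with $\cut_H(\phi') \le \lambda(\phi)$.
\end{itemize}

\begin{lem}\label{lem:model}
Let $G$ be connected with $m \ge 1$, and let $\ell_e$ $(e \in E)$ be positive integers with $\sum_e \ell_e \le 2m$. One can sample in expected polynomial time a $K$-model with $\E[\sum_e \ell_e \lambda(e)] \le \alpha m$, where $\alpha = O(\log K + \log\log n)$.
\end{lem}
\begin{proof}
Obtain $\Gamma$ by replacing each edge $e$ with a path of $\ell_e$ edges. It has at most $2m$ edges and $2m+1$ vertices. Apply Theorem~\ref{thm:metric} to get $F$ and $H$. Map each edge of $H$ to a simple $d_F$-shortest path between the locations of its endpoints. The {\em load} of an edge $f$ of $\Gamma$ is the number of these paths that use $f$. The loads outside $F$ sum to $\sum_{f} \len_F(f)$, so
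\[
\sum_{f \in E(\Gamma)} \min(\mathrm{load}(f), K) \le K|F| + \sum_{f \in E(\Gamma)} \len_F(f) .
\]
The right side has expectation $O(\log K + \log\log n) \cdot m$. For $e \in E$, let $f_e$ be an edge of least load on the path replacing $e$, and set $\lambda(e) := \min(\mathrm{load}(f_e), K)$. Then $\sum_e \ell_e \lambda(e)$ is at most the left side.

Concatenating routes gives, for each $e \in E$, a walk in $H$ between the endpoints of $e$. These walks are edge-disjoint, which proves (a).

For (b), first extend $\phi$ to $\Gamma$. On the path replacing $e = uv$, use the label $\phi(u)$ on $u$'s side of $f_e$, and $\phi(v)$ on the other side. The cut edges of $\Gamma$ are then exactly the edges $f_e$ with $e$ cut by $\phi$. Next, give each vertex of $H$ the label of its location. The path of each cut edge of $H$ uses a cut edge of $\Gamma$, so $\cut_H(\phi')$ is at most the total load of these edges $f_e$. If $\lambda(\phi) < K$, none of their loads was capped, and the total is $\lambda(\phi)$.
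\end{proof}

The multiplicative weights method (see~\cite{AHK12}) turns this average bound into a bound for every edge.

\begin{lem}\label{lem:mwu}
For any $G$ and $K \ge 2$, one can sample in expected time $\mathrm{poly}(n,K)$ a $K$-model with $\E[\lambda(e)] \le \beta_K$ for all $e \in E$. Here $\beta_K = c_1(\log K + \log\log n)$ for an absolute constant $c_1$.
\end{lem}
\begin{proof}
A disjoint union of $K$-models of the components is a $K$-model of $G$, and an isolated vertex is its own model. So assume that $G$ is connected and $m \ge 1$.

Let $T := K\lceil \log_2(m+1) \rceil$, and start with weights $w_1(e) := 1$. In round $\tau = 1, \dots, T$, apply Lemma~\ref{lem:model} with $\ell_e := \lceil m\, w_\tau(e)/w_\tau(E) \rceil$. These numbers sum to at most $2m$. Let $\lambda_\tau$ be the resulting function, and set
\[
w_{\tau+1}(e) := w_\tau(e)\,(1 + \lambda_\tau(e)/K) .
\]
Output the model from a uniformly random round.

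We have $w_\tau(e)/w_\tau(E) \le \ell_e/m$. So, given the earlier rounds, the expectation of $w_{\tau+1}(E)$ is at most $(1+\alpha/K)\, w_\tau(E)$. Hence $\E[w_{T+1}(E)] \le m \exp(\alpha T/K)$. On the other hand, $1+z \ge 2^z$ for $z \in [0,1]$, so every edge $e$ satisfies $w_{T+1}(E) \ge 2^{\sum_\tau \lambda_\tau(e)/K}$. Jensen's inequality now gives
\[
\frac{1}{T}\, \E\Big[\sum_{\tau} \lambda_\tau(e)\Big] \le \frac{K \log_2 m}{T} + \frac{\alpha}{\ln 2} \le 1 + 2\alpha. \qedhere
\]
\end{proof}

Given $k$, let $K \ge 2$ be the least power of two with $K > 2k\beta_K$. Then $K = O((k \log n)^2)$, so $\beta_K = O(\log k + \log\log n)$. Sample a $K$-model by Lemma~\ref{lem:mwu}, and fix $\phi$ with $\cut_G(\phi) \le k$. By Markov's inequality, with probability at least $1/2$ we have
\[
\lambda(\phi) \le 2\beta_K \cdot \cut_G(\phi) < K .
\]
Conditions (a) and (b) now prove Theorem~\ref{thm:embed}.

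\subsection{The Algorithm}
Suppose we want $l$ parts of prescribed sizes. Call a labeling of $V(H)$ by $\{1, \dots, l\}$ {\em feasible} if each label is used the prescribed number of times on $V$.

A feasible labeling of minimum $\cut_H$ can be found by the usual dynamic program on a rooted tree decomposition. A state consists of a bag, a labeling of the bag, and the number of already forgotten vertices of $V$ with each label. Its value is the least number of cut edges among those already processed. Each bag has $l^{O(\log n)} (n+1)^l$ states, so the running time is polynomial for fixed $l$. The algorithm is as follows.
\begin{itemize}
\item For each power of two $k \le n^2$, sample $n$ independent hosts by Theorem~\ref{thm:embed}.
\item Find an optimal feasible labeling of each host, and restrict it to $V$.
\item Return the restriction with the least $\cut_G$.
\end{itemize}
One of the values tried satisfies $\OPT \le k \le 2\max(\OPT,1)$. For this $k$, with probability at least $1 - 2^{-n}$, some host extends a fixed optimal solution at cost $O(\log \OPT + \log\log n) \cdot \OPT$. The dynamic program does at least as well, and restricting to $V$ does not increase the cost. This proves Corollary~\ref{cor:parts}.

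For two parts, we remove the term $\log\log n$ with the following theorem.

\begin{thm}[\cite{CLPPS19}]\label{thm:fpt}
Given an $n$-vertex graph and an integer $k$, one can decide in time $2^{O(k^3)} n^{O(1)}$ whether the graph has a bisection with at most $k$ crossing edges.
\end{thm}

If there is such a bisection, an optimal one can be found within the same bound. Indeed, we repeatedly delete an edge whose deletion lowers the optimum, until the optimum is $0$. We then distribute the components between the two sides by solving a subset sum instance.

Given an instance of $b$-Size Cut, let $k_0 := \lfloor (\log_2 n)^{1/3} \rfloor$ and $a := n + k_0 + 2$. Add to $G$ two disjoint cliques, of sizes $a$ and $a + n - 2b$. Each side of a bisection of the new graph has $a+n-b$ vertices. A bisection with at most $k_0$ crossing edges splits neither clique, and no side has room for both. So the side with the second clique contains exactly $b$ vertices of $G$. Conversely, every solution of $b$-Size Cut gives a bisection of the same cost.

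Therefore Theorem~\ref{thm:fpt} lets us, in polynomial time, either solve the instance exactly or conclude that $\OPT > k_0$. In the second case $\log\log n = O(\log \OPT)$, and Corollary~\ref{cor:parts} with $l = 2$ gives the ratio $O(\log \OPT)$. This proves Theorem~\ref{thm:main}.

Finally, run this algorithm for every size $1, \dots, b$, and return the set of least expansion. For the size of an optimal set, which has $k$ outgoing edges, it finds a set with $O(k \log k)$ outgoing edges. This proves Corollary~\ref{cor:sse}.

\end{document}
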